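# Diffusion, Local Limit Theorem and Recurrence for the Planar Rayleigh Gas

Claude

*Autonomous unpublished manuscript*

**Abstract.** A hard disc moves freely in the plane and collides elastically with the particles of an infinite ideal gas in equilibrium. For every density and every fixed mass ratio $M\ge10^7$ we prove three results. The diffusively rescaled trajectory converges to a nondegenerate Wiener process. The density of the displacement satisfies the local limit theorem. The disc almost surely visits every open set at arbitrarily large times. No physical parameter is sent to a limit, and all recollisions are retained.

## 1. Introduction

### 1.1 Motivation

Classical mechanics offers two basic models of Brownian motion. In the *Lorentz process* a point moves among immobile scatterers. For periodic planar configurations with finite horizon, Bunimovich and Sinai [BS] obtained the Wiener limit, Conze [C] and Schmidt [Sch] recurrence, and Szász and Varjú [SV] the local limit theorem. These results rest on a reduction to a hyperbolic system with compact phase space.

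The second model, the *Rayleigh gas*, is the one closer to Einstein's picture. A heavy body is driven by the impacts of light particles which do not interact with each other. Here there is no compact factor, and the medium has memory: a particle that has been hit may be hit again after an arbitrarily long time. A dynamical theory of this motion was the programme of Szász and Tóth [ST2, ST3]. Our aim is to prove, for the planar Rayleigh gas with fixed parameters, all three statements known for the periodic Lorentz process.

### 1.2 Statement of theorems

Choose units in which the radius of the disc, the mass of a gas particle and the temperature are 1. The disc has mass $M$, centre $Q_t$ and velocity $V_t$. Let $\varphi$ be the standard normal density on $\mathbb R^2$ and $\varphi_M(V)=M\varphi(\sqrt M\,V)$.

Initially $Q_0=0$ and $V_0$ has density $\varphi_M$. The gas is an independent Poisson process $\omega$ on $\{|x|>1\}$ with intensity
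$$\lambda(dx\,dv)=\rho\,\varphi(v)\,dx\,dv .$$
The evolution consists of free motion and elastic collisions with the disc.

**Theorem 1.1.** *Let $\rho>0$ and $M\ge10^7$. There is $\sigma\in(0,\infty)$ such that, as $t\to\infty$:*

(a) *$(Q_{st}/\sqrt t)_{s\ge0}$ converges in law in $C([0,\infty),\mathbb R^2)$ to $\sigma W$, where $W$ is a standard planar Wiener process, and $\mathbf E|Q_t|^2/t\to2\sigma^2$;*

(b) *$Q_t$ has a continuous density $p_t$, and*
$$\sup_{x\in\mathbb R^2}\Big|\,t\,p_t(x)-\frac1{2\pi\sigma^2}e^{-|x|^2/(2\sigma^2t)}\Big|\to0 .$$

**Theorem 1.2.** *Under the same assumptions, almost surely $\{t>0:Q_t\in G\}$ is unbounded for every nonempty open set $G\subset\mathbb R^2$.*

*Remark.* The mass threshold does not depend on the density, so the gas may be arbitrarily dense and recollisions arbitrarily frequent. The number $10^7$ is not optimized. A large mass is, however, essential in Section 3, and the case of a light disc is not settled here.

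### 1.3 Some history

On the line, with equal masses, the Wiener limit is due to Harris [Ha] and Spitzer [Sp]. For other fixed masses Sinai and Soloveichik [SS] and Szász and Tóth [ST1] obtained diffusive bounds, using the order of the particles on the line.

Holley [Ho] and Dürr, Goldstein and Lebowitz [DGL1, DGL2] derived the Ornstein–Uhlenbeck process as the mass ratio tends to infinity. Low density and mean field limits for tagged particles are treated, for instance, in [BGSR, MS, BL]. In all these regimes recollisions become negligible. With fixed parameters, Erdős and Tuyen [ET] proved ergodic properties of a body confined by a semipermeable barrier; see [BGST] for a survey. We know of no earlier limit theorem or recurrence result for a free disc in the plane at fixed mass and density.

Several of our tools have precedents:

- the forward–backward martingale decomposition of Lyons and Zheng [LZ], and the capacity bound of Kipnis and Varadhan [KV];
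- the exploration of a Poisson medium along the trajectory, as in Lutsko and Tóth [LT];
- couplings which restart after each failure, as in [BFG];
- the induction behind the Lovász local lemma [EL].

### 1.4 Probabilistic ideas: why is the plane critical?

The free trajectories through two unit discs at time distance $u$ have measure of order $u^{-2}$. This suggests that the number of particles hit both in the past and in the future behaves like $\iint(s+t)^{-2}ds\,dt$. In higher dimensions the corresponding integral converges. In the plane every dyadic scale contributes the same amount, and this amount need not be small.

Recurrence removes the divergence. A particle which links distant times is slow, so what matters is the *area* swept by the disc. If this area is $O(t/\log t)$, then the $j$-th scale contributes only $j^{-2}$. We prove the area bound before knowing any mixing. The key is that a sufficiently fast particle meets a heavy disc only once, in both directions of time.

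We then erase a given past. Prescribed collisions with fresh particles lead the disc away from the particles it has already hit. Afterwards it follows a sequence of independent pieces of equilibrium trajectories of growing lengths. The probability of this scenario is small, but large enough for it to occur by repeated trials.

Section 2 collects the prerequisites. Section 3 bounds the displacement and the area, and Section 4 constructs the coupling. Theorems 1.1 and 1.2 are proved in Sections 5 and 6. An elementary sublemma is left to the Appendix.

## 2. Prerequisites

Constants $C$ depend only on $M$ and $\rho$. We write $B(x,a)$ for a disc and $B(a)=B(0,a)$. For a time interval $I$, let $A(I)$ be the area of the 4-neighbourhood of $\{Q_t:t\in I\}$.

### 2.1 The dynamics

We identify $y=(x,v)$ with the *line* $y(t)=x+tv$. The measure $\lambda$ is invariant under translations of space and time. At a collision put $n=x-Q$ and $g=(V-v)\cdot n>0$. Then
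$$V'=V-\frac{2g}{M+1}\,n,\qquad v'=v+\frac{2Mg}{M+1}\,n .$$
Thus $v\cdot n=V\cdot n-g$ and $v'\cdot n=V'\cdot n+g$. The pair $(V,V')$ determines $n$ and $g=\frac{M+1}2|V-V'|$.

Let $w$ be the tangential component of $v$, and $\phi$ the standard normal density on $\mathbb R$. The flux of lines into the disc is
$$\rho\varphi(v)g\,dt\,dn\,dv=\frac{c(V,V')}{\varphi_M(V)}\,\phi(w)\,dt\,dV'dw,\qquad c(V,V')=\rho\Big(\frac{M+1}2\Big)^2\varphi_M(V)\,\phi(V\cdot n-g).\tag{2.1}$$
Conservation of energy gives $c(V,V')=c(V',V)$. With $\Pi$ the law of $\omega$, define the finite measure
$$d\mathfrak m=c(V,V')\,\phi(w)\,dV\,dV'\,dw\,\Pi(d\omega).$$
Here $\omega$ describes the particles not taking part in the collision.

**Lemma 2.1.** *Almost surely the motion exists for all times, with locally finitely many collisions. The state $(V_t,\omega_t)$ seen from the disc is stationary and invariant under rotations and time reversal. Its collisions have intensity $dt\,d\mathfrak m$. In particular,*
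$$\mathbf P\Big(\sup_{[0,t]}|V|>s\Big)\le C(1+t)e^{-Ms^2/3}.\tag{2.2}$$

*Proof.* On a torus of side $K$, the disc and a Poisson number of particles form a billiard. It is defined almost everywhere, preserves the Gibbs measure, and has the above flux measure on its collision section.

Fix $t$. By the flux formula, with probability tending to one as $K\to\infty$, all velocities involved in collisions during $[-t,t]$ are below $K^{1/2}$. With probability tending to one, no particle reaches $B(tK^{1/2}+1)$ in that time from outside $B(K/4)$ or by winding around the torus. On these events the torus motion is also a motion in the plane. It is unique, since a disc of bounded speed can meet only finitely many particles. Letting $K\to\infty$ gives the assertions. Finally, (2.2) follows by counting collisions with $|V'|>s$. ∎

We shall often use the following observation. If a collision occurs at time $t$, $s<t$, and $|Q_s-Q_t|\le u(t-s)$, then the incoming line satisfies
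$$|y(s)-Q_s|\ge1+(g-V\cdot n-u)(t-s).\tag{2.3}$$
For the outgoing line and $s>t$ the analogous bound holds with $g+V'\cdot n$.

### 2.2 Exploring the gas

Let $\Lambda_t$ be the set of lines which start outside the disc and meet it during $(0,t]$. The particles hit up to time $t$ are exactly those of $\omega\cap\Lambda_t$. Together with $V_0$ they determine $\Lambda_t$, which is therefore a stopping set. The following are standard consequences of this and of the Mecke formula [LP].

If $f(y)$ is allowed to depend on the path up to the first contact of $y$, then
$$\mathbf E\sum_{\omega\cap\Lambda_t}f=\mathbf E\int_{\Lambda_t}f\,d\lambda,\qquad \mathbf E\exp\Big(\sum_{\omega\cap\Lambda_t}f-\int_{\Lambda_t}(e^f-1)\,d\lambda\Big)\le1 .\tag{2.4}$$
By (2.1),
$$\int_{\Lambda_t}e^{a|v|}d\lambda\le C_a\int_0^t(1+|V_s|)\,ds .\tag{2.5}$$
In particular $\#(\omega\cap\Lambda_1)$ has all moments.

The *past* at time 0 consists of the path of the disc on $(-\infty,0]$ and the trajectories of the particles that have hit it. These particles are called *old*, and the past generates the $\sigma$-algebra $\mathcal F_0$. The present lines of the old particles form the set $O=\omega\cap\Lambda^-$, where $\Lambda^-$ is the backward analogue of $\Lambda_\infty$.

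Given the past, the remaining, *fresh* particles form a Poisson process off $\Lambda^-$. The same holds at stopping times. The set $Y$ of fresh particles hit during $(0,t]$ has conditional law
$$e^{-\lambda(\Lambda_t\setminus\Lambda^-)}\,\lambda^*(dY),\qquad \lambda^*=\sum_{k\ge0}\lambda^{\otimes k}/k!\,.\tag{2.6}$$
This law is carried by those $Y$, disjoint from $\Lambda^-$, all of whose members are hit in the system formed by the disc, $O$ and $Y$. If we condition only on $V_0$, the same formula holds with $O$ and $\Lambda^-$ empty.

For a deterministic $f$ with $0\le f\le b$ and any $\theta>0$, the time reversal of (2.4) gives
$$\mathbf P\Big(\sum_Of\ge\eta,\ \int_{\Lambda^-}f\,d\lambda\le m\Big)\le\exp\big((e^\theta m-\theta\eta)/b\big).\tag{2.7}$$

Finally put
$$\alpha=\sup_{t>0}\frac1t\int_0^t(1+|V_{-s}|)\,ds .$$
Parametrize a line of $\Lambda^-$ by the time $-s$ and the normal $n$ of its last contact. Then $y(t)=Q_{-s}+n+(t+s)v$. For $t\ge0$ and a Borel set $G$ of area $|G|$ we get
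$$\int_{\Lambda^-}(1+|v|)1_{y(t)\in G}\,d\lambda\le C\int_0^\infty(1+|V_{-s}|)\min\Big(1,\frac{|G|}{(t+s)^2}\Big)ds\le C\alpha\min\Big(\frac{|G|}t,|G|^{1/2}\Big).\tag{2.8}$$

### 2.3 Galilean invariance

**Lemma 2.2.** *For $t\ge1$, $Q_t$ has a density with $p_t\le C/t$ and $|\nabla p_t|\le Ct^{-3/2}$. If $I=[t,t+\tau]$ with $\tau\le\sqrt t$, then*
$$\sup_x\mathbf P\big(\operatorname{dist}(x,Q(I))\le3\big)\le C\|A(I)\|_2/t .\tag{2.9}$$

*Proof.* Adding $b$ to all initial velocities turns $Q_s$ into $Q_s+bs$. Put $\theta_b(v)=e^{b\cdot v-b\cdot b/2}$. By (2.6), every functional $f$ of the path on $[0,t]$ satisfies
$$\mathbf Ef(Q)=\mathbf E\big[f\big((Q_s-bs)_s\big)Z_b\big],\qquad Z_b=\theta_b(V_0)^M\prod_{\omega\cap\Lambda_t}\theta_b(v)\,\exp\Big(-\int_{\Lambda_t}(\theta_b-1)\,d\lambda\Big).\tag{2.10}$$

The function $Z_b$ is entire in $b\in\mathbb C^2$. For $|b|\le2t^{-1/2}$, the Cauchy–Schwarz inequality and (2.4) give
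$$(\mathbf E|Z_b|^2)^2\le\mathbf E\Big[|\theta_b(V_0)|^{4M}\exp\int_{\Lambda_t}\big(|\theta_b|^4-1-4\operatorname{Re}(\theta_b-1)\big)d\lambda\Big].$$
The integrand is $O(t^{-1}e^{C|v|})$. By (2.5), Jensen's inequality and stationarity, the right side is bounded. Cauchy's estimates now show that
$$Z^*=\sup_{|b|\le t^{-1/2}}\big(|Z_b|+t^{-1/2}|\nabla Z_b|\big)$$
is bounded in $L^2$.

Average (2.10) over real $b$ against a smooth probability density $\kappa$ supported in $B(t^{-1/2})$, with $\kappa\le Ct$ and $|\nabla\kappa|\le Ct^{3/2}$. This gives
$$p_t(x)=t^{-2}\,\mathbf E\big[(\kappa Z)\big((Q_t-x)/t\big)\big],$$
and both bounds on $p_t$ follow.

For (2.9) use the horizon $2t$. If the boosted path comes within distance 3 of $x$ during $I$, then $x+bt$ is within distance 4 of $Q(I)$. The set of such $b$ has area at most $A(I)/t^2$. So the probability is at most $C\,\mathbf E[Z^*A(I)]/t$. ∎

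## 3. Displacement and range of the disc

### 3.1 A rough bound

Let $J(V,V',\omega)$ be an $\mathbb R^2$-valued kernel and put $F=J/c$. Define
$$f^+(V,\omega)=\frac1{\varphi_M(V)}\int J(V,V',\omega)\,dV',\qquad f^-(V,\omega)=\frac1{\varphi_M(V)}\int J(V',V,\omega)\,dV',$$
$$N^\pm_t[F]=\sum_{\text{collisions in }(0,t]}F-\int_0^tf^\pm(V_s,\omega_s)\,ds .$$
Time reversal exchanges the roles of $N^+$ and $N^-$. We call $J$ a *flow* if $f^--f^+=V$. For a flow,
$$Q_t=N^+_t[F]-N^-_t[F].\tag{3.1}$$
For any smooth compactly supported probability density $\kappa$, the kernel
$$J_\kappa(V,V')=M^{-1}\nabla_V\big[\varphi_M(V)\kappa(V'-V)\big]$$
is a flow. Indeed, its integral over $V'$ is $-V\varphi_M(V)$, and its integral over $V$ is zero.

**Lemma 3.1.** $\mathbf P(\sup_{t\le T}|Q_t|>T^{2/3})\le CT^{-4000}$.

*Proof.* Let $T$ be large and $s^2=12003\,M^{-1}\log T$. By (2.2), the speed exceeds $s$ during $[0,T]$ with probability at most $CT^{-4000}$.

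Use $J_\kappa$, with $\kappa$ a rescaled fixed bump supported in $\{7s\le M|h|\le8s\}$. On the support of $F$ we have $3s\le g\le5s$. If one of $|V|,|V'|$ is at most $s$, then (2.1) gives
$$|F|\le Ce^{25s^2}\le CT^{1/20}.$$

As long as the speed has not exceeded $s$, (2.3) shows that every line contributing to $N^+$ makes its first contact since time 0. By (2.4), $N^+$ stopped when the speed first exceeds $s$ is a martingale. Its jumps are at most $CT^{1/20}$ and their intensity is at most $C(1+s)$. By Burkholder's inequality, its maximum on $[0,T]$ has $L^p$ norm at most $C_pT^{3/5}$ for every $p$.

The same applies to $N^-$ read backwards from $T$. Now use (3.1) with $p$ large. ∎

### 3.2 A flow without recollisions

For the motion started from $(V,\omega)$ let
$$u(V,\omega)=\sup_{t\ne0}|Q_t|/|t| ,$$
and let $u^-$ and $u^+$ be the suprema over $t<0$ and $t>0$. Use (2.2) up to time $e^{Ms^2/12}$ and Lemma 3.1 afterwards. This gives
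$$\mathbf P(u>s)\le Ce^{-Ms^2/4}\qquad(s\ge1).\tag{3.2}$$
Consider the two sets of collisions
$$E^+=\{g-V\cdot n\ge1+u^-(V,\omega)\},\qquad E^-=\{g+V'\cdot n\ge1+u^+(V',\omega)\}.$$
By (2.3), on $E^+$ the colliding particle was never hit before, and on $E^-$ it is never hit again.

**Proposition 3.2.** *There is a flow such that $F$ vanishes off $E^+\cap E^-$ and $F\in L^{16}(\mathfrak m)$. If $F_R$ is the average of $F$ over the gas outside $B(R)$, then $\|F-F_R\|_{L^8(\mathfrak m)}\le CR^{-30}$.*

*Proof.* Start with $J_\kappa$, where $\kappa$ is supported in $B(1/M)$. We reroute each of its small jumps through two larger ones.

For $k\ge0$ put $s_k=2^k$. Let $h_k$ be independent and uniform on $\{7s_k\le M|h|\le8s_k\}$, and put $V_k=V+h_k$. Let $k^*$ be the least $k$ for which
$$u(V,\omega),\ u(V',\omega),\ u(V_k,\omega)\le s_k .$$
Replace the jump $V\to V'$ by $V\to V_{k^*}\to V'$, with the same weight $J_\kappa(V,V')$, and average over the $h_k$. This defines $J$. The intermediate velocity contributes equally to $f^+$ and $f^-$, so $J$ is a flow provided $k^*$ is finite almost everywhere, which is shown below.

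If $k^*=k$, both new jumps have $3s_k\le g\le5s_k$, and all three speeds are at most $s_k$. Hence both jumps lie in $E^+\cap E^-$. By (2.1) and the symmetry of $c$, the part $F^{(k)}$ of $F$ coming from $k^*=k$ satisfies
$$|F^{(k)}|\le Ce^{20s_k^2}.$$

By *mass* we mean the measure $|J_\kappa|\,dV\,dV'\,d\Pi$ multiplied by the law of the $h_k$. For any set $\mathcal A$ of states, the Cauchy–Schwarz inequality gives
$$\int(1+|V|)\varphi_M(V)\,1_{\mathcal A}(V+h,\omega)\,dV\,d\Pi\le Ce^{M|h|^2}\,\mathbf P(\mathcal A)^{1/2}.\tag{3.3}$$
If $k^*\ge k\ge1$, then $u>s_{k-1}$ at one of $V,V',V_{k-1}$. By (3.2) and (3.3), this event has mass at most $Ce^{-Ms_k^2/40}$. Thus $k^*$ is finite, and
$$\int|F^{(k)}|^{16}d\mathfrak m\le Ce^{(300-M/40)s_k^2}.$$
So $F\in L^{16}(\mathfrak m)$.

For the last assertion, define $u_R$ like $u$, but using only the particles initially in $B(R)$ and only the times $|t|\le\sqrt R$. We have $\max(u,1)=\max(u_R,1)$ provided that:

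- the speed stays below $R^{1/4}$ for $|t|\le\sqrt R$;
- no particle from outside $B(R)$ enters $B(R/2)$ in that time;
- $|Q_t|\le|t|$ for $|t|\ge\sqrt R$.

These conditions fail with probability at most $CR^{-2000}$. Let $k^*_R$ be defined from $u_R$. If $k^*_R\ne k^*$, then the equality fails at $V$, at $V'$, or at some $V_k$ with $k\le k^*$. By (3.3), this has mass at most
$$CR^{-1000}+C\sum_k\min\big(e^{-Ms_k^2/40},\,e^{s_k^2}R^{-1000}\big)\le CR^{-500}.$$
So $F$ is within $CR^{-500}$ in $L^1(\mathfrak m)$ of a function depending only on $V,V'$ and the gas in $B(R)$. Hence $\|F-F_R\|_1\le CR^{-500}$. Interpolation with $L^{16}$ finishes the proof. ∎

### 3.3 The range

**Proposition 3.3.** *For $T\ge2$,*
$$\Big\|\sup_{t\le T}|Q_t|\Big\|_4\le C\sqrt T,\qquad \|A([0,T])\|_2\le\frac{CT}{\log T}.$$

*Proof.* Write $F=\sum_R\Delta_R$, summed over $R=2,4,8,\dots$, where $\Delta_2=F_21_{E^+}$ and $\Delta_R=(F_R-F_{R/2})1_{E^+}$. Let $N^R=N^+[\Delta_R]$.

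The number of $E^+$-collisions in $[0,1]$ is at most $\#(\omega\cap\Lambda_1)$, which has all moments. By Hölder's inequality and Proposition 3.2, the total variation of $N^R$ on $[0,1]$ has $L^4$ norm at most $CR^{-30}$.

Let $\mathcal H_t$ be generated by $V_s$ and $\omega_s\cap B(R)$ for $s\le t$. A collision belongs to $E^+$ exactly when the defining inequality holds for the actual earlier path. Indeed, in either case (2.3) shows that the earlier motions with and without the colliding particle coincide. Hence $N^R$ is adapted to $\mathcal H_t$.

Moreover, by (2.3), adding the particle of an $E^+$-collision at time $t$ changes neither the path before $t$ nor any $\mathcal H_{t-R}$-measurable variable. The formula $dt\,d\mathfrak m$ for the collision intensity therefore gives
$$\mathbf E\Big[\int_{iR}^{(i+1)R}H(Q_t)\cdot dN^R_t\ \Big|\ \mathcal H_{(i-1)R}\Big]=0\tag{3.4}$$
for bounded $H$ and $i\ge0$. So these integrals form a martingale difference sequence along even $i$, and another along odd $i$.

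Take $H=\nabla\psi(\cdot-x)$, where $\psi$ is smooth with compact support, and regard the integrals as elements of $L^2(dx)$. The $L^2(dx)$ norm of such an integral is at most $\|\nabla\psi\|_2$ times the total variation of $N^R$ on its interval. This remains true if we first take the supremum over its upper limit.

Apply Burkholder's inequality in the Hilbert space $L^2(dx)$, and Doob's inequality in its vector-valued form, with the supremum inside the $L^2(dx)$ norm [HNVW, §3.2]. We obtain
$$\bigg\|\Big(\int\sup_{t\le T}\Big|\int_0^t\nabla\psi(Q_s-x)\cdot dN^R_s\Big|^2dx\Big)^{1/2}\bigg\|_4\le C\|\nabla\psi\|_2\,(1+T/R)^{1/2}R^{-29}.$$
Summing over $R$ bounds the corresponding expression for $N^+[F]$ by $C\|\nabla\psi\|_2\sqrt T$. For $N^-[F]$, reverse time at $T$, use $E^-$, and translate $x$ by $Q_T$. Now (3.1) and the chain rule give
$$\bigg\|\Big(\int\sup_{t\le T}\psi(Q_t-x)^2dx\Big)^{1/2}\bigg\|_4\le\|\psi\|_2+C\sqrt T\,\|\nabla\psi\|_2 .$$

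For large $T$ choose a logarithmic cutoff $0\le\psi\le1$, equal to 1 on $B(4)$ and to 0 outside $B(T^{1/4})$, with $\|\nabla\psi\|_2^2\le C/\log T$. The inner integral dominates $A([0,T])$, which proves the second bound. The first follows from the same argument with constant $H$. ∎

## 4. Erasing the memory

Throughout this section $r$ is a large integer, $o(1)$ refers to $r\to\infty$, and
$$U=r^{20},\qquad\gamma=e^{-r},\qquad\delta=\gamma^{10},\qquad L=r^{4/3}.$$

### 4.1 Kicks

A *kick* changes the velocity from $V$ to $V^*$, where $|V|,|V^*|\le2U$, within a prescribed time window of length $\delta$. It uses two fresh particles, called *probes*.

The first probe collides at a uniform time in the first half of the window and produces a velocity uniform in $B((6U,0),U)$. The second collides at a uniform time in the second half and produces $V^*$. Their tangential velocities are standard normal.

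The speed of the disc stays below $7U$, and both collisions have $100U\le g\le CU$. By (2.3), a probe colliding at time $t$ has no other contact with the disc, provided that
$$|Q_s-Q_t|\le7U|s-t|\quad\text{for all }s.\tag{4.1}$$
If $V^*$ has a density bounded by $\delta^{-2}$, then by (2.1)
$$\text{the joint law of the two probes is at most }e^{r^{41}}\lambda\otimes\lambda .\tag{4.2}$$
To *steer* the disc to a given velocity means to kick it with $V^*$ uniform in the $\delta$-neighbourhood of that velocity.

### 4.2 Escape from the old particles

Let $z_1$ and $z_2$ be independent and uniform in $B(r^{3/2})$ and $B(r)$. They define a *nominal path* $\bar Q$ on $[0,r^2]$. It flies straight to $z_1$ at speed $U$, rests there until time $L$, flies straight to $z_2$ at speed $U$, and rests there.

A past is called *$r$-regular* if it has the following properties.

- **(R1)** $\alpha\le1+\sqrt{\log r}$, and $|Q_{-s}|\le r+s^{3/4}$ for all $s\ge0$.
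- **(R2)** At most $r^4$ old lines visit $B(2r^{3/2})$ during $[0,L+1]$, and they have speed at most $r$. No old particle is in $B(1+\gamma)$ at time 0.
- **(R3)** With probability at least $1-r^{-1/8}$, the pair $(z_1,z_2)$ is *admissible*, which means:
  - **(A1)** No old line comes within distance 3 of $z_1$ during $[0,L]$, or of $z_2$ during $[L,\infty)$.
  - **(A2)** For each flight, each line counted in (R2) has an impact parameter, relative to the flying disc, which differs from 1 by at least $r^{-12}$.
  - **(A3)** The beginnings and ends of the flights, and the times at which old lines enter the nominal disc during the flights, are at mutual distances at least $\gamma$.

**Lemma 4.1.** *The past is $r$-regular with probability at least $1-Cr^{-4000}$.*

*Proof.* The maximal ergodic inequality for $e^{M|V|^2/4}$ and Jensen's inequality give $\mathbf P(\alpha>1+x)\le Ce^{-Mx^2/4}$. Together with Lemma 3.1 this proves (R1). Property (R2) holds even for all particles of $\omega$, outside a set of probability $Ce^{-r}$. Assume both.

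Let $f_1(y)$ and $f_2(y)$ be the probabilities that $y$ violates the two parts of (A1). Then $f_1+f_2\le C/r$. Computing the area swept by a line, we find
$$f_1(y)\le Cr^{-3}\Big(1_{|y(0)|\le2r^{3/2}}+\int_0^L|v|\,1_{|y(t)|\le2r^{3/2}}\,dt\Big).$$
So (2.8) gives $\int_{\Lambda^-}f_1\,d\lambda\le C\alpha Lr^{-3/2}=C\alpha r^{-1/6}$.

By (R1), a line of $\Lambda^-$ which is within distance 3 of $z_2$ at a time $t\ge L$ has speed at most $Ct^{-1/4}$. It therefore moves less than 1 in time $t^{1/5}$. Splitting $[L,\infty)$ into intervals of such lengths and using (2.8), we get $\int_{\Lambda^-}f_2\,d\lambda\le C\alpha L^{-1/5}$.

By (2.7) with $\theta=1$, we have $\sum_O(f_1+f_2)\le r^{-1/7}$ outside a set of probability $e^{-\sqrt r}$. This controls (A1).

For (A2), let $e$ be the direction of a flight and $x$ the relative position of the particle at its beginning. The impact parameter differs from $|x\wedge e|$ by at most $r^{-12}$. The set of directions with $\big||x\wedge e|-1\big|\le2r^{-12}$ has measure at most $Cr^{-6}$. Given the starting point of the flight, $e$ has density at most $Cr^{1/2}$. Hence (A2) fails with probability at most $Cr^4r^{1/2}r^{-6}$.

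During a flight, the entry times of all lines of $\omega$ form a Poisson process of intensity at most $CU$. So (A3) fails with joint probability at most $CU^2\gamma$, and Markov's inequality completes the proof. ∎

Fix a regular past and an admissible pair. The *guided escape* is the following motion of the disc, the old particles and probes. At the beginning and at the end of each flight, steer the disc to the new nominal velocity. After each collision with an old particle, wait for a time $\gamma^7$ and then steer back to the nominal velocity.

**Sublemma.** *On $[0,r^2]$ the guided escape stays within $\gamma^5$ of $\bar Q$, has speed at most $7U$, and uses at most $r^4+4$ kicks. Every old particle is hit at most once. This happens during a flight, and the particle leaves with speed at least $r^{13}$.*

The proof is in the Appendix. Condition (4.1) holds by (R1). By (2.5), (2.6) and (4.2), the law of the guided escape is at most $e^{Cr^{45}}$ times the true conditional law of the motion given the past.

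### 4.3 Clean blocks

A *block* of length $\ell$ consists of the equilibrium path on $[0,\ell]$ and the particles hit during that time. Its law is invariant under time reversal. Given $K$, call the block *clean* if:

1. the backward rays of its particles from time 0 miss $B(Q_0,2)$, and their forward rays from time $\ell$ miss $B(Q_\ell,2)$;
2. $|Q_t-Q_0|$ and $|Q_{\ell-t}-Q_\ell|$ are at most $K\min(t,t^{3/4})$ for $0\le t\le\ell$;
3. $|Q_\ell-Q_0|\le K\sqrt\ell$.

**Lemma 4.2.** *There are $K$ and $c_0>0$ such that every interval $[t,2t]$ with $t$ large contains an integer $\ell$ for which a block is clean with probability at least $c_0$.*

We call such an $\ell$ a *clean length*.

*Proof.* Let $\mathcal C^-$ be the event that no old particle has a forward ray meeting $B(2)$. Let $\mathcal C^+$ be its time reversal, and $\mathcal I$ the invariant $\sigma$-algebra of the time-one map.

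By the Borel–Cantelli lemma, almost every past is $r$-regular for all large $r$. The guided escape ends, at time $r^2$, in a state belonging to $\mathcal C^-$. Indeed, untouched old particles obey (A1). The other particles have speed at least $r^{13}$, and their last collision occurred in $B(2r^{3/2})$ before time $L+1$. So, given almost any past, $\mathcal C^-$ occurs at a later integer time with positive probability.

The invariant event $\{\mathbf P(\mathcal C^-|\mathcal I)=0\}$ is determined by the past, by the backward ergodic theorem. On it, $\mathcal C^-$ almost surely never occurs at integer times. This event is therefore null. By reversal, also $\mathbf P(\mathcal C^+|\mathcal I)>0$ almost surely.

Let $\mathcal C^\pm_K$ be the intersection of $\mathcal C^\pm$ with the event $\{|Q_{\pm t}|\le K\min(t,t^{3/4})\text{ for all }t\ge0\}$. By Lemma 3.1 these events increase to $\mathcal C^\pm$. Hence, for some $c_0>0$ and all large $K$,
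$$\mathbf E\big[\mathbf P(\mathcal C^+_K|\mathcal I)\,\mathbf P(\mathcal C^-_K|\mathcal I)\big]\ge3c_0 .$$
By the mean ergodic theorem, for large $t$ some integer $\ell\in[t,2t]$ has the property that $\mathcal C_K^+$ at time 0 and $\mathcal C_K^-$ at time $\ell$ occur together with probability at least $2c_0$. This gives conditions 1 and 2. By Proposition 3.3, condition 3 fails with probability at most $c_0$ if $K$ is large. ∎

### 4.4 The coupling

Consider two pasts ending with the same velocity, and translate their endpoints to the origin. Take a third system with this velocity and an equilibrium gas $\omega$. Continue each past using its own old particles and the points of $\omega$ outside its own set $\Lambda^-$. Run the three systems until the first collision which is not common to all of them.

We call this the *common gas coupling*. Up to the stopping time all three systems explore the same lines, so each has its correct law and may afterwards be continued according to (2.6). The two pasts are *$T$-matched* if the coupling lasts for a time $T$ with probability at least $c_0/4$.

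**Proposition 4.3.** *Let $T$ be large, $r=\lfloor(\log T)^{1/100}\rfloor$ and $\varepsilon=1/\log r$. There are an integer $T_0\le T^{1-\varepsilon}$ and a set of* good *pasts, of probability at least $1-C(\log T)^{-40}$, with the following property. The continuations of any two good pasts on $[0,T_0]$ can be coupled so that they end in $T$-matched pasts with probability at least $e^{-\sqrt{\log T}}$.*

*Proof.*

**Step 1: the construction.** Put $t_1=r^2$. Choose a clean length $\ell_k\in[t_k^{1+\varepsilon},2t_k^{1+\varepsilon}]$ and put $t_{k+1}=t_k+\ell_k+r$. Let $N$ be the last index with $t_N\le T^{1-\varepsilon}$, and set $T_0=t_N$. Redefine $\ell_N$ to be a clean length in $[T,2T]$, with $t_{N+1}=t_N+\ell_N$. Then
$$N\le C(\log r)^2,\qquad t_{k+1}\ge7t_k,\qquad\int_{t_k}^{t_{k+1}}\frac{dt}{t\log t}\le C\varepsilon\qquad(k\le N).\tag{4.3}$$

Take two $r$-regular pasts. For each choose $(z_1,z_2)$ independently, conditioned to be admissible. Choose independent blocks of lengths $\ell_1,\dots,\ell_N$, each conditioned to be clean. The law of each is at most $c_0^{-1}$ times the equilibrium law. The same blocks are used for both pasts.

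Continue each past by a nominal path. It equals $\bar Q$ up to time $t_1$. It then follows the translated block $k$ on $[t_k,t_k+\ell_k]$ and rests until $t_{k+1}$. Block $k$ together with the rest following it is *piece $k$*. The past together with $\bar Q$ is *piece 0*.

By conditions 2 and 3 of cleanness, the nominal path satisfies
$$|Q_t|\le Ct^{3/4}\quad(t\ge t_1),\qquad |Q_{t_k}|\le C\sqrt{t_k},\qquad |Q_t-Q_s|\le C(t-s)^{3/4},\tag{4.4}$$
where in the last bound $s$ and $t$ lie in pieces $1\le i<k$.

For $0\le i<k$, let $E_{ik}$ be the event that, for one of the two pasts, one of the following *conflicts* occurs.

- **(a)** The forward ray of a particle of block $i$ comes within distance 2 of the nominal path during piece $k$. For $i=0$ we use the old lines.
- **(b)** The backward ray of a particle of block $k$ comes within distance 2 of the nominal path during piece $i$. We disregard the rest immediately preceding block $k$, which for $k=1$ means the times $[L+1,t_1]$.

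**Step 2: conflicts between blocks.** Let $1\le i<k$. The event $E_{ik}$ depends only on the blocks $i,\dots,k$. We claim that
$$\mathbf P(E_{ik})\le\frac C{\log r}\,\frac{t_{i+1}}{t_k}.\tag{4.5}$$

A conflict involves a line which is near the path at times $s$ and $t$ in pieces $i$ and $k$, with $t-s\ge r$. Suppose $t-s\in[u,2u)$ with $u$ dyadic. By (4.4) the line has speed at most $Cu^{-1/4}$.

Cut the possible ranges of $s$ and $t$ into intervals $I$ and $I'$ of length at most $u^{1/5}$. During such an interval the line moves less than 1. A line is determined by its positions at two times. So the lines belonging to given $I,I'$ have measure at most $CA(I)A(I')/u^2$.

The range of $t$ has length at most $2u$. The range of $s$ has length at most $2u'$, where $u'=\min(u,t_{i+1})$. By Proposition 3.3, the expected sums of the areas are at most $Cu/\log u$ and $Cu'/\log u'$.

For (b), fix the earlier blocks, remove the conditioning of block $k$ at the cost of a factor $c_0^{-1}$, and apply (2.4). For (a), do the same with block $i$ explored backwards from its end. In both cases the probability is at most
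$$C\sum_u\frac{u'}{u\,\log u'\,\log u}.$$
For $k=i+1$ the sum runs over $u\ge r/2$ and is at most $C/\log r$. For $k>i+1$ it runs over $u\ge t_k/4$ and is at most $Ct_{i+1}/(t_k\log^2r)$. This proves (4.5).

**Step 3: conflicts with the past.** Cut $[t_k,t_{k+1}]$ into intervals $I$ with left endpoints $t_I$ and lengths comparable to $t_I^{1/5}$. By (R1) and (4.4), a line causing $E_{0k}$ during $I$ has speed at most $Ct_I^{-1/4}$. Hence at time $t_I$ it is within distance 3 of the path over $I$.

Consider (b). Let $\Gamma$ be the set of lines coming within distance 2 of the relevant part of piece 0. That part ends before $t_k/2$, and $\int_0^{t_1}(1+|\dot{\bar Q}|)\,dt\le Ct_1$. The computation (2.8), for discs of radius 2, gives
$$\lambda\{y\in\Gamma:y(t)\in G\}\le C\alpha|G|/t\qquad(t\ge t_k).$$
Here the lines still inside the disc when that part ends contribute only $C|G|/t^2$. By (2.4), Proposition 3.3 and (4.3), the probability of (b), given everything before block $k$, is at most
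$$C\alpha\sum_I\frac{\mathbf EA(I)}{t_I}\le C\alpha\varepsilon=o(1).$$

For (a), let $\tilde Q$ be an unconditioned block, started at time $t_k$ from an independent uniform point of $B(C\sqrt{t_k})$ and resting after its end. Here $C$ is the constant in (4.4). Define the deterministic function
$$q_k(y)=\sum_I\mathbf P\big(\operatorname{dist}(y(t_I),\tilde Q(I))\le3\big).$$
Each term is at most $C|I|/(t_I\log t_I)$. For $t_I\le2t_k$ this follows from the uniform starting point, and for $t_I>2t_k$ from Lemma 2.2, in both cases together with Proposition 3.3. Thus (4.3) and (2.8) give
$$q_k\le C\varepsilon,\qquad\int_{\Lambda^-}q_k\,d\lambda\le C\alpha\varepsilon .$$

Call a past *good* if it is $r$-regular and
$$\sum_{y\in O}q_k(y)\le(\log\log r)^{-1/2}\qquad\text{for all }k\le N .$$
Apply (2.7) with $\theta=\frac14\log\log r$. The probability that the past is regular but not good decays faster than any power of $r$. By Lemma 4.1, good pasts have the stated probability.

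From now on both pasts are good. For $k\ge2$, condition on the pairs $(z_1,z_2)$ and on the blocks up to $k-2$. By Lemma 2.2 applied to block $k-1$, the starting point of block $k$ has density at most $C/t_k$. It lies in $B(C\sqrt{t_k})$ and is independent of block $k$. For $k=1$ the same holds, without conditioning, for the starting point $z_2$. So the conditional probability of (a) is at most $C\sum_Oq_k=o(1)$.

**Step 4: avoiding all conflicts.** Let $G_k$ be the event that no $E_{ij}$ with $j\le k$ occurs, and let $G_0$ and $G_{-1}$ be the whole space. The event $E_{ik}$, $i\ge1$, is independent of $G_{i-1}$. Steps 2 and 3 therefore give, uniformly in $k$,
$$\mathbf P(G_{k-1})-\mathbf P(G_k)\le o(1)\Big(\mathbf P(G_{k-2})+\sum_{i=1}^{k-1}7^{-(k-i-1)}\,\mathbf P(G_{i-1})\Big).$$
If $\mathbf P(G_j)\ge\frac12\mathbf P(G_{j-1})$ for all $j<k$, the right side is $o(1)\mathbf P(G_{k-1})$. By induction,
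$$\mathbf P(G_k)\ge\tfrac12\mathbf P(G_{k-1})\qquad(k\le N).$$

Now replace block $N$ by an unconditioned one. Let $\xi$ consist of the pairs $(z_1,z_2)$, the first $N-1$ blocks and the initial velocity of block $N$. Let $\pi(\xi)$ be the conditional probability that block $N$ is clean and $G_N$ holds. Then $\mathbf E\pi\ge\frac12c_0\mathbf P(G_{N-1})$, and $\pi=0$ off $G_{N-1}$. Hence
$$S=\{\pi\ge c_0/4\}\quad\text{satisfies}\quad\mathbf P(S)\ge c_02^{-N-1}.$$
On $S$ the initial speed of block $N$ is at most $K$.

**Step 5: realizing the nominal paths.** For $\xi\in S$, replace $\bar Q$ by the guided escape. At the beginning of each later rest, steer the disc to velocity 0. In the last $\delta$ units of time before each $t_k$, kick it to the initial velocity of block $k$. Translate each block, with its particles, to the actual position of the disc. All deviations from the nominal path are at most $(N+1)\gamma^5<1/2$.

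This is a true mechanical motion on $[0,T_0]$, and the particles of the blocks and the probes are fresh:

- The probes satisfy (4.1), by (R1) and condition 2 of cleanness.
- The particles of a block avoid the adjacent rests by condition 1, and everything else by the absence of conflicts.
- Untouched old particles avoid the pieces $k\ge1$ by the absence of conflicts.
- Old particles hit during the escape have speed at least $r^{13}$, and by (4.4) they are never reached again.

If block $N$ is clean and $G_N$ holds, the same list shows that block $N$ can be appended to both motions. The common gas coupling then lasts for a time $\ell_N\ge T$. So for $\xi\in S$ the two motions end in $T$-matched pasts.

It remains to compare with the true law (2.6). The measure of the lines met by a concatenated path is at most the sum of the measures for its parts. The factor $\lambda^*$ splits into the product of the factors of the parts. Indeed, the fresh particles are uniquely assigned to the parts by their collision times, and $\lambda$ is translation invariant.

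Each block contributes at most $c_0^{-1}$ times its own weight (2.6), its initial velocity being produced by a kick. There are at most $2r^4$ kicks, each covered by (4.2). By (2.5), the lines met during the escape and the rests have measure at most $Cr^2$.

Thus, restricted to $S$, the law of each of the two constructed motions is at most $e^{Cr^{45}}$ times its true conditional law. Multiply their joint law by $e^{-Cr^{45}}$ and couple the remainders independently. The probability of success is at least
$$c_02^{-N-1}e^{-Cr^{45}}\ge e^{-\sqrt{\log T}}.\qquad∎$$

## 5. Proof of the Main Theorem

Fix a large integer $T$, and start from two independent equilibrium pasts. At an integer time, if one of the current pasts is not good, run the systems independently for one unit of time. If both are good, make an *attempt* as in Proposition 4.3. If the attempt ends in matched pasts, run the common gas coupling until it stops, and then continue independently until the next integer time. Repeat up to time $T$.

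Given the joint history, each system is always continued according to its correct conditional law. Hence both $Q$ and $Q'$ are equilibrium trajectories, and $Q'$ is independent of the initial past of $Q$.

Put $T'=T(\log T)^{-20}$. We need three estimates.

- The expected number of integer times up to $T$ at which one of the pasts is not good is at most $CT(\log T)^{-40}$. So this number exceeds $T'/2$ with probability at most $C(\log T)^{-20}$.
- Each run of the common gas coupling reaches time $T$ with conditional probability at least $c_0/4$. So there are more than $\log T$ runs with probability at most a negative power of $T$.
- Each attempt leads to such a final run with conditional probability at least $\frac14c_0e^{-\sqrt{\log T}}$. Except with probability $O(1/T)$, there are at most $e^{2\sqrt{\log T}}$ attempts. Their total duration is $o(T')$, because $T_0\le T^{1-\varepsilon}$.

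Consequently, outside an event of probability $C(\log T)^{-20}$,
$$\text{the two velocities agree on $[0,T]$ except on at most $1+\log T$ intervals of total length at most $T'$.}\tag{5.1}$$

By Proposition 3.3, the largest displacement over a subinterval of $[0,T]$ of length at most $T'$ has $L^4$ norm at most
$$C(T/T')^{1/4}\sqrt{T'}=C\sqrt T(\log T)^{-5}.$$
On the exceptional event use Hölder's inequality and $\|Q_T\|_4\le C\sqrt T$. We obtain $\|Q_T-Q'_T\|_2\le C\sqrt T(\log T)^{-4}$. Since $Q'_T$ is centred and independent of the first past,
$$\|\mathbf E[Q_T\,|\,\mathcal F_0]\|_2\le C\sqrt T(\log T)^{-4}.\tag{5.2}$$

The sequence of increments $Q_k-Q_{k-1}$ is ergodic. To see this, take a bounded function of finitely many consecutive increments. Its Birkhoff limit is determined by the past. By (5.1), the limits for two independent pasts coincide, so the limit is constant.

We now use the theorem of Maxwell and Woodroofe [MW]. Let $S_n$ be the partial sums of a stationary ergodic square-integrable sequence, and let $\mathcal G_0$ be generated by its terms up to time 0. If
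$$\sum_n n^{-3/2}\|\mathbf E[S_n|\mathcal G_0]\|_2<\infty,$$
then $S_n$ differs by $o(\sqrt n)$ in $L^2$ from a martingale with stationary ergodic square-integrable increments.

By (5.2), this applies to $Q_n$, coordinate by coordinate. The martingale central limit theorem gives convergence of the finite-dimensional distributions to those of a Wiener process, and convergence of the covariance. By rotation invariance the limiting covariance is $\sigma^2$ times the identity. Proposition 3.3 gives $\mathbf E|Q_t-Q_s|^4\le C|t-s|^2$, hence tightness. The bound $p_t\le C/t$ excludes $\sigma=0$. This proves part (a).

By Lemma 2.2, the densities $x\mapsto t\,p_t(\sqrt t\,x)$ are uniformly Lipschitz. By part (a), they converge weakly to the Gaussian density. Their convolutions with a fixed smooth, compactly supported probability density therefore converge uniformly on $\mathbb R^2$. Shrinking the support of that density and using the Lipschitz bound proves part (b). ∎

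## 6. Recurrence of the planar Rayleigh gas

*Proof of Theorem 1.2.* We begin with the classical argument relating range and recurrence. For $0<\eta<1$ let
$$a=\mathbf P(|Q_k|>\eta\text{ for all integers }k\ge1).$$
Consider the integers $j\in[1,n]$ at which the shifted event occurs. The corresponding positions $Q_j$ are $\eta$-separated. Hence
$$\tfrac\pi4\eta^2an\le\mathbf EA([0,n])=o(n),$$
so $a=0$. As each $Q_k$ has a density, it follows that $\liminf_{k\to\infty}|Q_k|=0$ almost surely.

By stationarity and time reversal, almost surely every $Q_t$ with $t$ rational is a limit point of $Q_s$ as $s\to-\infty$. So, almost surely, if the past path misses an open disc $D$, then the future path misses $D$ as well.

On the other hand, almost every past is $r$-regular for all large $r$. The probability that the first nominal flight passes through the concentric disc of half the radius of $D$ stays bounded away from zero as $r\to\infty$. By (R3), some admissible pair has this property. The corresponding guided escape enters $D$. Thus, given almost any past, the future path enters $D$ with positive probability.

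It follows that the past path almost surely meets $D$. Taking a countable family of discs, we see that it is dense in the plane. By reversal and stationarity, the path after any integer time is dense as well. ∎

## Appendix: Proof of the Sublemma

Call a time *disturbed* if it lies in the window of a kick or in a waiting period. We argue by induction over the collisions. As long as the assertions hold, there have been at most $r^4+4$ kicks, and at undisturbed times the velocity is within $\delta$ of the nominal one. Therefore
$$|Q_t-\bar Q_t|\le8U(r^4+4)(\gamma^7+\delta)+r^2\delta\le\gamma^5 .$$

*First contacts.* By (A1), an untouched old particle is not hit during a rest. During a flight only the lines counted in (R2) matter. Relative to the nominal disc, such a particle moves linearly with speed at least $U/2$. It starts at distance at least $1+\gamma$ from the centre and ends at distance at least 3.

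By (A2) there are two possibilities. Either the particle stays at distance at least $1+\gamma$ and is not hit, or it crosses the unit circle inwards with normal speed at least $Ur^{-6}/2$. In the second case the actual collision occurs within time $\gamma^4$ of the nominal crossing. By (A3), it occurs at an undisturbed time, at distance at least $\gamma/2$ from the other disturbances. Hence $g\ge r^{14}/3$. The speed of the disc after this collision is at most $2U$, so the next kick is allowed.

*No second contact.* At this collision
$$V\cdot n=g+v\cdot n\ge g-r>0,\qquad v'\cdot n=V\cdot n+\frac{M-1}{M+1}\,g .$$
So $|v'|\ge r^{13}$. Also, $v'\cdot n$ exceeds by at least $g/2$ the $n$-component of the nominal velocity, both in this flight and in the following rest.

Let $d(t)=(x(t)-Q_t)\cdot n-1$, where $x(t)$ is the position of the particle. During the waiting period $d$ grows to $g\gamma^7$. The following kick reduces it by at most $7U\delta$, which is much smaller. At undisturbed times $d$ then grows at rate at least $g/3$. The next disturbance comes at least $\gamma/3$ later, and all later disturbances together reduce $d$ by at most $\gamma^5$. Thus $d$ stays positive until the end of the following rest.

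If the collision occurred during the first flight, then from time $L$ on the particle is at distance at least $r^{13}L/2$ from the origin, beyond the reach of the disc. Finally, the speed bound and (R1) give (4.1), so the probes have no further contacts. This completes the induction. ∎
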